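\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm,algpseudocode,float}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\title{Exponential Error Suppression and Local Decoding of Surface Codes\\ up to the Optimal Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum-likelihood decoding of surface codes, with perfect or noisy measurements, and more generally of translation-invariant matching graphs on $\ZZ^d$. A noise level is called decodable if the optimal failure probability tends to zero on patches of every fixed aspect ratio. We prove that at \emph{every} decodable noise level the failure probability is exponentially small in the code distance, the syndrome has a finite Markov length, and a decoder running in linear expected time succeeds. The first two properties characterize decodability. The decoder adapts the good-cell/bad-cell scheme that Abbe, Baccelli and Sankararaman introduced for community detection. The main step of the proof is a union bound showing that the Bhattacharyya parameter of a logical bit behaves like a connection probability in percolation.
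\end{abstract}

\section{Introduction}

Decoding is the task of inferring, from the outcomes of parity checks, which logical error has affected a quantum code. Dennis, Kitaev, Landahl and Preskill \cite{dklp} showed that for the surface code this can be done below a threshold noise level. Simulations place the threshold of the optimal decoder near $10.9\%$ when checks are measured perfectly \cite{hpp}, and near $3.3\%$ when measurements are as noisy as the qubits \cite{ohno}. The proofs in \cite{dklp} count error paths, and reach only $3.7\%$ and $1.1\%$. In this paper we treat the whole range of noise below the optimal threshold.
\\

\textbf{Model Overview} - Each edge of a lattice is flipped independently. The decoder sees the parity of the flipped edges at each vertex, except on two boundaries. It must estimate the total parity on one of these boundaries. The square lattice describes bit-flip noise, and the cubic lattice describes repeated noisy measurements. Adding diagonal edges gives circuit-level noise, when the $X$ and $Z$ syndromes are decoded separately.
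\\

\textbf{Problem Statement} - We consider three questions about the decodable phase.
\begin{enumerate}
\item Is the optimal failure probability exponentially small in the distance throughout this phase? This is widely assumed, see for instance \cite{worm}.
\item Is the Markov length, the decay length of conditional mutual information, finite throughout this phase? Sang and Hsieh \cite{sh} gave numerical evidence for this, and used it to identify the decoding transition with a transition of mixed states. With noisy measurements, Negari, Ellison and Hsieh \cite{neh} expect a single point of divergence, but note that their argument does not exclude others. For perfect measurements, the best proof we know below threshold covers $p<0.029$ \cite{ykvl}.
\item Can a local or linear-time decoder attain the optimal threshold? Numerically, minimum-weight matching does not \cite{whp}. With noisy measurements, even polynomial-time decoding throughout the phase is argued only non-rigorously in \cite{worm}.
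\end{enumerate}

\textbf{Remark on the Definition of the Threshold} - We define the threshold $p_c$ by asking that the optimal failure probability tend to zero, at no particular rate, on boxes of every fixed aspect ratio. The same $p_c$ results if one uses only square patches and asks that the memory survive for every polynomial number of rounds (Corollary \ref{cor:life}). On exact cubes and tori our converse is polynomial: for $p\ge p_c$ the failure probability is at least a fixed power of the size. We do not prove that it stays bounded away from zero there.
\\

\textbf{Main Results and Technical Contributions} - We answer all three questions in the affirmative. The cell scheme of our decoder comes from the work of Abbe, Baccelli and Sankararaman \cite{abs} on community detection in Euclidean random graphs. They couple the data with an \emph{information graph}, whose clusters can be flipped without changing the observations, and so turn an estimation problem into a percolation problem. Their algorithm solves the problem cell by cell, and succeeds because the cells with a wrong local solution are sparse.

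The information graph of \cite{abs} has independent edges, and locates the threshold only in special cases. Ours is the set of edges on which the true error differs from a posterior sample. It loses only a factor of two: it joins the two boundaries with probability between the optimal failure probability and twice that (Lemma \ref{lem:info}).
\\

\textbf{Central Technical Challenges} - The price is that this graph is a dependent percolation model, for which we have neither positive association nor monotonicity in the boundary condition. We therefore work with the Bhattacharyya parameter $\beta$ of the logical bit. It is monotone and submultiplicative across cutsets, by data processing. The main step (Lemma \ref{lem:union}) is that $\beta$ also obeys a union bound over the regions that a crossing path can use, \emph{with no loss in the constant or the exponent}. These three properties allow a finite-size argument at any noise level.

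\subsection{Organization of the paper}

Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:info} develops the information graph. Section \ref{sec:decay} proves exponential decay and finiteness of the Markov length. The decoder is described in Section \ref{sec:algo} and analyzed in Section \ref{sec:analysis}. Section \ref{sec:lower} proves the converse for cubes and tori, and Section \ref{sec:related} discusses earlier work.

\section{Mathematical Framework and Problem Statement}
\label{sec:model}

Distances are in the $\ell_\infty$ norm $|\cdot|$. We write $\Lambda_n=\{u\in\ZZ^d:|u|\le n\}$ and $\partial\Lambda_n=\{u:|u|=n\}$. Edge sets are identified with vectors over $\mathbb{F}_2$, and $(\partial z)_u$ is the parity of the degree of $u$ in the edge set $z$. Information is measured in bits. Constants $C,c>0$ depend only on the graph and the error rates, and may change from line to line.

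\subsection{The Decoding Graph}

Fix $d\ge2$ and a translation-invariant graph $G$ on $\ZZ^d$ whose edges join vertices at distance $1$. Each edge has a translation-invariant rate $p_e\in(0,1/2]$. The \emph{error} $Z$ contains each edge $e$ independently with probability $p_e$. In the \emph{standard model}, $G$ is the nearest-neighbor lattice and all rates equal $p$.

\subsection{The Decoding Problem}

\begin{definition}
A \emph{patch} $(H,A,B)$ is a finite graph $H$ with rates on its edges, together with two disjoint vertex sets $A,B$. Its \emph{syndrome} $s$ is the restriction of $\partial Z$ to the vertices outside $A\cup B$, which we call \emph{observed}. Its \emph{logical bit} is $\xi=\sum_{u\in A}(\partial Z)_u \bmod 2$. We write $f(H,A,B)$ for the least error probability of an estimator of $\xi$ from $s$.
\end{definition}

Since $\partial Z$ has even weight, $A$ and $B$ play symmetric roles. Edges inside $A$, or inside $B$, affect neither $s$ nor $\xi$.

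Let $R_i(\ell,k)$ be the patch induced by $G$ on the box with $u_i\in[0,\ell]$ and all other coordinates in $[0,k\ell]$, with $A$ and $B$ the faces $u_i=0$ and $u_i=\ell$. In the standard model with $d=2$ this is a rectangular surface code. With $d=3$ it is a surface code measured repeatedly.

We also use the torus $\TT_L=G/(L\ZZ)^d$, $L\ge3$, on which all of $s=\partial Z$ is observed. The \emph{class} $\xi(z)\in\mathbb{F}_2^d$ lists, for each $i$, the parity of the edges of $z$ between the hyperplanes $u_i=L-1$ and $u_i=0$. We write $f(\TT_L)$ for the least error probability in estimating $\xi(Z)$. A subgraph with even degrees crosses all parallel cuts with the same parity. It therefore has class zero if it misses a hyperplane in each direction.

\begin{definition}
The rates are \emph{decodable} if $f(R_i(\ell,k))\to0$ as $\ell\to\infty$, for all $i$ and $k$. In the standard model, $p_c$ is the supremum of the decodable values of $p$.
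\end{definition}

\subsection*{Notation - The Bhattacharyya Parameter}

For a bit $\xi$ and an observation $O$ taking finitely many values, let
\[
f(\xi|O)=\sum_o\min_{j}\PP[O=o,\xi=j],\qquad
\beta(\xi|O)=2\sum_o\sqrt{\PP[O=o,\xi=0]\,\PP[O=o,\xi=1]} .
\]
Neither quantity increases when $O$ is refined. Neither changes when a function of $O$ is added to $\xi$, or when independent data are appended to $O$. By Cauchy--Schwarz,
\begin{equation}\label{eq:fb}
2f\le\beta\le2\sqrt f .
\end{equation}
For a patch we set $\beta(H,A,B)=\beta(\xi|s)$. If the pairs $(s^j,\xi^j)$, $1\le j\le k$, are independent, expanding the sum gives
\begin{equation}\label{eq:prod}
\beta\big(\xi^1\,\big|\,s^1,\dots,s^k,\ \xi^1+\xi^2,\dots,\xi^1+\xi^k\big)=\prod_{j=1}^k\beta(\xi^j|s^j).
\end{equation}

\section{Main Results}
\label{sec:results}

\subsection{Exponential Decay below the Threshold}

\begin{theorem}\label{thm:main}
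Let $\varepsilon_d=(4d\,3^d)^{-2}$. The following are equivalent.
\begin{enumerate}
\item[(a)] The rates are decodable.
\item[(b)] For a single even $\ell\ge2$, $\max_i f(R_i(\ell,3))<\varepsilon_d$.
\item[(c)] There are $C,c>0$ such that every patch on a subgraph $H$ of $G$, or of a torus $\TT_L$, satisfies
\[ \beta(H,A,B)\le C|A|\,e^{-c\,\dist(A,B)} . \]
\end{enumerate}
When they hold, $f(\TT_L)\le Ce^{-cL}$. The set of decodable rates is open and is preserved by lowering the rates.
\end{theorem}

In the standard model, (b) holds for small $p$, and $p=1/2$ is not decodable. The decodable set is therefore exactly $(0,p_c)$. For $p\ge p_c$, the failure probability of $R_1(\ell,3)$ is at least $\varepsilon_d$ at every even size.

\subsection{Lower Bound for Cubes and Tori}

\begin{theorem}\label{thm:lower}
In the standard model with $p\ge p_c$, both $f(R_1(L,1))$ and $f(\TT_L)$ are at least $cL^{-16(d-1)}$ for all $L\ge8$.
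\end{theorem}

\begin{corollary}\label{cor:life}
In the standard model with $d=3$, consider a square patch stored for $T\ge1$ rounds, that is, the box $[0,L]^2\times[0,T]$ with $A,B$ the faces $u_1=0,L$. If $p<p_c$, the optimal failure probability is at most $CLTe^{-cL}$. If $p\ge p_c$ and $T=L^{34}$, it tends to $1/2$.
\end{corollary}

\subsection{The Markov Length}

\begin{theorem}\label{thm:markov}
If the rates are decodable, then for every $L$ and every partition $X,Y,W$ of the vertices of $\TT_L$,
\[ I(s_X;s_W\mid s_Y)\le C|X|^2e^{-c\,\dist(X,W)} . \]
If they are not, then $I(s_X;s_W\mid s_Y)\ge9^{-d}/2$ for $X=\Lambda_m$ and $W=\{|u|\ge3m\}$, whenever $m\ge1$ and $L>6m$.
\end{theorem}

For $d=3$, the first statement bounds the spacetime Markov length of \cite{neh}. For $d=2$, the formula of \cite{sh} for the quantum conditional mutual information of the dephased toric code across an annulus can be written as $I(s_X;s_W\mid s_Y,\sum_{u\in X}s_u)$. By the chain rule, this is at most $I(s_X;s_W\mid s_Y)$. The dephased toric code thus has a finite Markov length for every $p<p_c$.

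\subsection{Algorithm and Decoding at the Optimal Threshold}

\begin{theorem}\label{thm:algo}
Suppose that the rates are decodable. The decoders of Section \ref{sec:algo} have the following properties on $\TT_L$.
\begin{enumerate}
\item[(i)] For $2\le w\le L/5$, {\ttfamily Local-Sample} returns $\hat Z$ with $\partial\hat Z=s$ and $\xi(\hat Z)=\xi(Z)$, with probability at least $1-CL^de^{-cw}$. Each bit of $\hat Z$ uses only the syndrome within distance $Cw$.
\item[(ii)] For a suitable constant $w$, {\ttfamily Local-Sample} followed by {\ttfamily Clean-Up} runs in expected time $O(L^d)$ and fails with probability at most $C\exp(-cL^{1/5})$.
\item[(iii)] If {\ttfamily Clean-Up} is replaced by minimum-weight matching on the cells, the time is polynomial and the failure probability is at most $Ce^{-cL}$.
\end{enumerate}
\end{theorem}

By (i), windows of side $O(\log L)$ suffice at every decodable noise level.

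\section{The Information Graph}
\label{sec:info}

\subsection{Proof Roadmap}

We first relate connections in the information graph to decoding (Lemmas \ref{lem:info}--\ref{lem:two}). We then prove three inequalities for $\beta$ (Lemmas \ref{lem:mono}--\ref{lem:union}). The whole section applies to arbitrary finite graphs.

\subsection{Swapping along the Information Graph}

Fix a patch. Given $s$, let $Z'$ be an independent sample from the conditional law of $Z$. The \emph{information graph} is $\omega=Z+Z'$. It has even degree at every observed vertex. An \emph{$A$--$B$ path} is a self-avoiding path from $A$ to $B$ with no interior vertex in $A\cup B$. We write $A\leftrightarrow B$ if $\omega$ contains one.

Let $\mu(z)=\PP[Z=z]$. If $\gamma\subseteq z+z'$, adding $\gamma$ to both $z$ and $z'$ exchanges their values on $\gamma$. Hence
\begin{equation}\label{eq:swap}
\mu(z)\mu(z')=\mu(z+\gamma)\mu(z'+\gamma).
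\end{equation}
Suppose that $\gamma\subseteq\omega$ is chosen as a function of $\omega$ and has even degree at the observed vertices. Then the \emph{swap} $(Z,Z')\mapsto(Z+\gamma,Z'+\gamma)$ is an involution. It preserves $s$, $\omega$ and the law of the pair.

We will also use a parity fact. \emph{If $z,z'$ have the same syndrome and different logical bits, then $z+z'$ contains an $A$--$B$ path.} Otherwise the components of $z+z'$ that meet $A$ would avoid $B$, and their degrees would have an odd sum.

\begin{lemma}\label{lem:info}
$f(H,A,B)\le\PP[A\leftrightarrow B]\le2f(H,A,B)\le\beta(H,A,B)$.
\end{lemma}
\begin{proof}
The logical bit of $Z'$ is a randomized estimator, and it is correct unless $A\leftrightarrow B$. This gives the first inequality. On the event $A\leftrightarrow B$, swap along an $A$--$B$ path chosen as a function of $\omega$. This flips the logical bit of $Z$. So $\xi$ is uniform given $s$ and this event, which gives the second inequality. The third is \eqref{eq:fb}.
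\end{proof}

\begin{lemma}\label{lem:decouple}
Let $U$ and $V$ be the restrictions of $Z$ to the edges touching $A$ and $B$, respectively. The law of $(s,U,V)$ is within total variation distance $\beta(H,A,B)$ of the law that has the same $(s,U)$ and $(s,V)$ marginals and makes $U,V$ independent given $s$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the union of the components of $\omega$ that meet $A$. By swapping, $(s,Z+\gamma)$ has the law of $(s,Z)$. Unless $A\leftrightarrow B$, the set $Z+\gamma$ agrees with $Z'$ on the edges touching $A$, and with $Z$ on those touching $B$. Since $Z$ and $Z'$ are independent given $s$, the claim follows from Lemma \ref{lem:info}.
\end{proof}

\begin{lemma}\label{lem:two}
If all vertices of $H$ are observed, two distinct vertices $u,v$ are connected in $\omega$ with probability at most $\beta(H,\{u\},\{v\})$.
\end{lemma}
\begin{proof}
Let $P(s)=\PP[\partial Z=s]$, let $s'$ be $s$ with its entries at $u$ and $v$ flipped, and let $r=P(s')/P(s)$. Consider the pairs with syndrome $s$ whose sum connects $u$ to $v$. To both members add a path from $u$ to $v$ in their sum, chosen as a function of the sum. This is an injection into the pairs with syndrome $s'$. By \eqref{eq:swap}, the connection probability given $s$ is at most $\min(1,r^2)\le\sqrt r$. Averaging gives $\sum_s\sqrt{P(s)P(s')}$, which equals $\beta(H,\{u\},\{v\})$.
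\end{proof}

\subsection{Three Inequalities for the Bhattacharyya Parameter}

A \emph{sub-patch} of $(H,A,B)$ is a patch $(H',A',B')$, where $H'$ is obtained from $H$ by deleting edges, $A'\subseteq A$ and $B'\subseteq B$. To it we attach the observation
\[ O'(z)=\big(z\text{ on the deleted edges},\ \partial z\text{ outside }A'\cup B'\big). \]
This observation determines $s$. It is equivalent to the syndrome of the sub-patch together with independent data, and the two logical bits differ by a function of it. Therefore
\begin{equation}\label{eq:genie}
\beta(\xi\mid O'(Z))=\beta(H',A',B'),
\end{equation}
and the same holds for $f$.

\begin{lemma}[Monotonicity]\label{lem:mono}
Passing to a sub-patch, or lowering rates within $(0,1/2]$, does not increase $\beta$ or $f$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:genie}. For the second, write the noisier error as the less noisy one plus an independent error, and reveal the latter.
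\end{proof}

\begin{lemma}[Series law]\label{lem:series}
Split the edges of $H$ between two graphs $H_1,H_2$, so that no edge of $H_1$ touches $B$ and no edge of $H_2$ touches $A$. Let $S$ be disjoint from $A\cup B$ and contain every vertex touched by edges of both graphs. Then
\[ \beta(H,A,B)\le\beta(H_1,A,S)\,\beta(H_2,S,B). \]
\end{lemma}
\begin{proof}
Let $(s^1,\xi^1)$ and $(s^2,\xi^2)$ be the syndromes and logical bits of the two patches on the right. These pairs are independent, $\xi^1=\xi$, and $s$ determines $s^1$ and $s^2$. Moreover
\[ \sum_{u\in S}s_u=\xi^1+\xi^2+\sum_u s^1_u \pmod 2 . \]
So $(s^1,s^2,\xi^1+\xi^2)$ is a function of $s$, and \eqref{eq:prod} applies.
\end{proof}

\begin{lemma}[Union bound]\label{lem:union}
Let $(H_i,A_i,B_i)$ be sub-patches such that every $A$--$B$ path of $H$ is an $A_i$--$B_i$ path of $H_i$ for some $i$. Then
\[ \beta(H,A,B)\le\sum_i\beta(H_i,A_i,B_i). \]
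\end{lemma}
\begin{proof}
Let $P_j(s)$ be the probability of syndrome $s$ and logical bit $j$. Consider all pairs $(z,z')$ with a common syndrome $s$ and with logical bits $0$ and $1$, respectively. Give such a pair the weight
\[ \frac{\mu(z)\mu(z')}{\sqrt{P_0(s)P_1(s)}} . \]
The total weight is $\beta(H,A,B)/2$. By the parity fact, we can choose, as functions of $z+z'$, an $A$--$B$ path $\gamma\subseteq z+z'$ and an index $i$ for which $\gamma$ is an $A_i$--$B_i$ path of $H_i$. By \eqref{eq:swap},
\[ \Phi(z,z')=(z'+\gamma,\ z+\gamma) \]
is a weight-preserving involution of our set of pairs.

Let $O_i$ be the observation attached to the $i$-th sub-patch. Fix $i$ and a value $o$ of $O_i$, and let $s$ be the syndrome that $o$ determines. Let $m_i(o)$ be the total weight of the pairs with index $i$ and $O_i(z)=o$. We may assume $P_0(s)P_1(s)>0$, since otherwise there are no such pairs. Summing freely over $z'$ gives
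\[ m_i(o)\le\PP[O_i=o,\xi=0]\,\sqrt{P_1(s)/P_0(s)} . \]
On the other hand, $\gamma$ lies in $H_i$ and has its endpoints in $A_i\cup B_i$, so $O_i(z+\gamma)=O_i(z)$. Thus $\Phi$ maps these pairs to pairs whose \emph{second} member has observation $o$. Summing freely over the first member gives
\[ m_i(o)\le\PP[O_i=o,\xi=1]\,\sqrt{P_0(s)/P_1(s)} . \]
The geometric mean of the two bounds is
\[ m_i(o)\le\sqrt{\PP[O_i=o,\xi=0]\,\PP[O_i=o,\xi=1]} . \]
Sum over $o$ and $i$, and use \eqref{eq:genie}.
\end{proof}

\section{Exponential Decay and Proof of Theorems \ref{thm:main} and \ref{thm:markov}}
\label{sec:decay}

For $0\le m<n$, let $b(m,n)=\beta(G[\Lambda_n],\Lambda_m,\partial\Lambda_n)$, where $G[\Lambda_n]$ is the induced subgraph. For any patch on a subgraph of $G$,
\begin{equation}\label{eq:loc}
A\subseteq v+\Lambda_m\ \text{ and }\ B\subseteq\{u:|u-v|\ge n\}\quad\Longrightarrow\quad\beta(H,A,B)\le b(m,n).
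\end{equation}
To see this, enlarge $H$, $A$ and $B$ by Lemma \ref{lem:mono}, and discard the edges inside $B$. The same holds on $\TT_L$ when $n<L/2$.

\subsection{The Finite-Size Criterion}

\begin{proposition}\label{prop:ren}
For $m\ge1$ and $n>3m$,
\[ b(m,3m)\le2\sum_{i=1}^d\beta(R_i(2m,3)),\qquad b(m,n)\le3^d\,b(m,3m)\,b(m,n-2m). \]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:union}, $b(m,3m)$ is at most the sum of $\beta(G[\Lambda_{3m}],\Lambda_m,F)$ over the $2d$ faces $F$ of $\Lambda_{3m}$. For the face $u_i=3m$, enlarge $\Lambda_m$ to $\Lambda_{3m}\cap\{u_i\le m\}$ and discard the edges inside this set. What remains is a translate of $R_i(2m,3)$. The opposite face is treated in the same way. This proves the first inequality.

For the second, apply Lemma \ref{lem:series} with $S=\partial\Lambda_{3m}$, with $H_1=G[\Lambda_{3m}]$, and with $H_2$ made of the other edges of $G[\Lambda_n]$. This gives
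\[ b(m,n)\le b(m,3m)\,\beta(H_2,S,\partial\Lambda_n). \]
The $3^d$ boxes $v+\Lambda_m$ with $v\in\{-2m,0,2m\}^d$ cover $S$. By Lemma \ref{lem:union} and \eqref{eq:loc},
\[ \beta(H_2,S,\partial\Lambda_n)\le\sum_v\beta\big(H_2,S\cap(v+\Lambda_m),\partial\Lambda_n\big)\le3^d\,b(m,n-2m).\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Clearly (c) implies (a), and (a) implies (b). Assume (b) with $\ell=2m$. By Proposition \ref{prop:ren} and \eqref{eq:fb},
\begin{equation}\label{eq:kappa}
\kappa:=3^d\,b(m,3m)<3^d\cdot2d\cdot2\sqrt{\varepsilon_d}=1 .
\end{equation}
Induction with Proposition \ref{prop:ren} gives $b(m,(2k+1)m)\le\kappa^k$ for $k\ge1$. By \eqref{eq:loc}, it follows that $b(0,n)\le Ce^{-cn}$. For a general patch and $1\le n<\dist(A,B)$, Lemma \ref{lem:union} and \eqref{eq:loc} give
\[ \beta(H,A,B)\le\sum_{u\in A}\beta(H,\{u\},B)\le|A|\,b(0,n). \]
On a torus, the condition $n<L/2$ holds automatically. This proves (c).

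Now consider $\TT_L$ with all vertices observed. By Lemma \ref{lem:two} and (c),
\begin{equation}\label{eq:conn}
\PP[u\text{ and }v\text{ are connected in }\omega]\le Ce^{-c|u-v|}.
\end{equation}
If $\xi(\omega)\ne0$, some component of $\omega$ has non-zero class, and hence diameter at least $L/2-1$. A union bound over $u,v$ gives
\begin{equation}\label{eq:torus}
f(\TT_L)\le\PP[\xi(Z')\ne\xi(Z)]\le Ce^{-cL}.
\end{equation}
Finally, (b) is an open condition on the rates, and it is preserved by lowering them (Lemma \ref{lem:mono}). \qed

\subsection{Proof of Theorem \ref{thm:markov}}

Let $\beta=\beta(\TT_L,X,W)$. The syndrome of this patch is $s_Y$. By Lemma \ref{lem:decouple}, we can construct $\tilde s_X$ with the following properties: it has the law of $s_X$ given $s_Y$, it is independent of $s_W$ given $s_Y$, and $\PP[\tilde s_X\ne s_X]\le\beta$. Let $\mathsf H$ denote entropy. Fano's inequality, with the bound $2\sqrt t$ for the binary entropy of $t$, gives
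\[ I(s_X;s_W\mid s_Y)=\mathsf H(\tilde s_X\mid s_Y,s_W)-\mathsf H(s_X\mid s_Y,s_W)\le\mathsf H(\tilde s_X\mid s_X)\le(2+|X|)\sqrt\beta . \]
The first claim now follows from Theorem \ref{thm:main}(c).

If the rates are not decodable, then $b(m,3m)\ge3^{-d}$ for every $m$, since $\kappa<1$ in \eqref{eq:kappa} implies (c). For the stated $X$ and $W$ we have $\beta=b(m,3m)$. The bit $\xi=\sum_{u\in X}s_u$ is a function of $s_X$, and also of $(s_Y,s_W)$. Hence
\[ I(s_X;s_W\mid s_Y)\ge\mathsf H(\xi\mid s_Y)\ge2f(\xi|s_Y)\ge\beta^2/2\ge9^{-d}/2. \]
This proves the second claim. \qed

\section{Algorithm for Decoding}
\label{sec:algo}

\subsection{Key Idea behind the Algorithm - Sampling Cell by Cell}

By \eqref{eq:torus}, an exact posterior sample is a good correction. By Lemma \ref{lem:decouple}, its restriction to a cell can be drawn, with small error, from the syndrome near that cell. With cells of constant size, this goes wrong on a sparse set of cells. What is left is then a decoding problem with \emph{weak} noise on the lattice of cells.

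\subsection{Notation and Definitions}

Let $M=\lfloor L/w\rfloor$. Split each axis of $\TT_L$ into $M$ intervals with lengths in $[w,2w)$, the first starting at $0$. Their products are the \emph{cells}. The cells are the points of $\ZZ_M^d$, which we view as a graph by joining cells at distance $1$. Distances between cells are measured in $\ZZ_M^d$, and the class of an edge set of $\ZZ_M^d$ is defined as before.

Each edge of $\TT_L$ is \emph{owned} by the cell of one of its endpoints, according to a fixed rule. The \emph{window} of a cell is the union of the cells within distance $1$ of it. Color the cells greedily with $K=5^d$ colors, so that distinct cells of the same color are at distance at least $3$. Each cell has its own independent random seed.

Finally, let $a_k=25^{k+1}$, and let $k_*$ be the largest $k$ with $a_k\le M$. For parts (ii) and (iii) of Theorem \ref{thm:algo}, we may assume that $L$ is large.

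\subsection{Algorithm Description in Pseudo Code}

\begin{algorithm}[H]
\caption{Local-Sample}
\begin{algorithmic}[1]
\For{$j=1,\dots,K$ and each cell $x$ of color $j$}
\State Condition $Z$ on $\partial Z=s$ in the window of $x$, and on $Z=\hat Z$ on the previously assigned edges that touch this window.
\State Draw $\hat Z$ on the edges owned by $x$ from this conditional law. If the conditioning event has probability zero, set these values to $0$.
\EndFor
\State \Return $\hat Z$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{Clean-Up}
\begin{algorithmic}[1]
\State Let $D_0$ be the set of cells in which $s+\partial\hat Z$ has odd weight, and let $F=\emptyset$.
\For{$k=0,\dots,k_*-1$}
\State Call the cells of $D_0+\partial F$ \emph{defects}. Let $N$ be the set of cells within distance $2a_k$ of a defect.
\For{each component of $N$ that contains an even number of defects, and whose projection on each axis has at most $8a_k+1$ points}
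\State Add to $F$ the subset of a spanning tree of the component whose odd vertices are its defects.
\EndFor
\EndFor
\State \Return $\xi(\hat Z)+\xi(F)$
\end{algorithmic}
\end{algorithm}

\section{Analysis and Proof of the Algorithm}
\label{sec:analysis}

Throughout this section the rates are decodable, and $Z'$ is an exact posterior sample on $\TT_L$.

\subsection{Local Analysis}

Call a set of cells \emph{closed} if, along with any cell $x$, it contains all cells of earlier colors within distance $2$ of $x$.

\begin{proposition}\label{prop:couple}
For a closed set $\mathcal S$, one can couple $(Z,\hat Z)$ and $(Z,Z')$ so that $\hat Z=Z'$ on all edges owned by $\mathcal S$, with probability at least $1-C|\mathcal S|e^{-cw}$.
\end{proposition}
\begin{proof}
Given $s$, both $\hat Z$ and $Z'$ are independent of $Z$. Generate both of them cell by cell on $\mathcal S$, in the order of the colors. An edge touching the window of $x$ is owned by a cell within distance $2$ of $x$. Since $\mathcal S$ is closed, the rule for $\hat Z$ uses only values already generated on $\mathcal S$. It therefore suffices to bound, at each step, the total variation distance between the two sampling rules, averaged over the exact process. In this average we may replace $Z'$ by $Z$, since $(s,Z')$ and $(s,Z)$ have the same law.

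Consider the step for a cell $x$. Let $H$ be $\TT_L$ with the edges of the earlier steps deleted, and let $t$ be the boundary of the restriction of $Z$ to $H$. Let $A$ be the set of endpoints of the edges owned by $x$, and let $B$ be the complement of the window of $x$. Then $|A|\le(2w+2)^d$ and $\dist(A,B)\ge w$. By Theorem \ref{thm:main}(c),
\[ \beta:=\beta(H,A,B)\le Ce^{-cw}. \]
Write $t=(t_0,t_A,t_B)$, where $t_0$ is the part outside $A\cup B$, and let $Z_x$ be the error on the edges owned by $x$. The exact rule is the law of $Z_x$ given $t$. The local rule is the law $q$ of $Z_x$ given $(t_0,t_A)$.

Let $\lambda$ be the law of $(t,Z_x)$. By Lemma \ref{lem:decouple}, $\lambda$ is within $\beta$ of a law $\nu$ that has the same $(t_0,t_A,Z_x)$ marginal, and under which $(t_A,Z_x)$ and $t_B$ are independent given $t_0$. Writing $\lambda_t,\nu_t$ for the marginals of $t$, we have $\nu=\nu_t\otimes q$. The average distance between the two rules is thus
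\[ \|\lambda-\lambda_t\otimes q\|_{\rm TV}\le\|\lambda-\nu\|_{\rm TV}+\|\nu_t-\lambda_t\|_{\rm TV}\le2\beta . \]
Summing over the cells of $\mathcal S$ completes the proof.
\end{proof}

By induction on $j$, the output on a cell of color $j$ is a function of the syndrome in the cells within distance $2j$ and of their seeds. It is also a function of the errors and seeds owned by those cells. Taking $\mathcal S$ to be the set of all cells and using \eqref{eq:torus}, we obtain Theorem \ref{thm:algo}(i).

Let $\Delta=Z+\hat Z$. Following the truth-good cells of \cite{abs}, we single out the cells where the local solution is wrong.

\begin{definition}
A cell is \emph{T-Bad} if it contains a vertex that has odd degree in $\Delta$, or that is connected in $\Delta$ to a vertex at distance at least $w$. The set of T-Bad cells is $\Bad_0$.
\end{definition}

\begin{lemma}\label{lem:sparse}
For every set $S$ of cells, $\PP[S\subseteq\Bad_0]\le\delta^{|S|}$, where $\delta=\delta(w)$ does not depend on $L$ and tends to $0$ as $w\to\infty$.
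\end{lemma}
\begin{proof}
Whether $x$ is T-Bad depends only on $\Delta$ on the edges owned by the cells within distance $1$ of $x$. The smallest closed set containing these cells lies within distance $2K+1$ of $x$. By Proposition \ref{prop:couple}, we may replace $\Delta$ by $\omega=Z+Z'$ at a cost of $Ce^{-cw}$ in probability. All degrees in $\omega$ are even, so \eqref{eq:conn} and a union bound give $\PP[x\in\Bad_0]\le Ce^{-cw}$.

The event $x\in\Bad_0$ is determined by the errors and seeds owned by the cells within distance $2K+1$ of $x$. Such events are independent for cells at mutual distance greater than $4K+2$. Every $S$ contains at least $|S|/(8K+5)^d$ such cells.
\end{proof}

\subsection{Combinatorial Analysis}

Let $\pi$ send each edge of $\TT_L$ joining two different cells to the corresponding edge of $\ZZ_M^d$, and every other edge to zero. Extend $\pi$ linearly. It preserves the class, and $\partial\pi(\Delta)=D_0$. Call an edge set \emph{trivial} if it has even degrees and class zero. Define
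\[ \Bad_{k+1}=\{x\in\Bad_k:\ a_k<|x-y|\le10a_k\text{ for some }y\in\Bad_k\}. \]

\begin{proposition}\label{prop:inv}
For $0\le k\le k_*$, after $k$ steps of {\ttfamily Clean-Up}, the set $\pi(\Delta)+F$ is the sum of a trivial set and a set $\Gamma_k$ whose vertices are within distance $a_k$ of $\Bad_k$. Moreover, the vertices of $\Gamma_0$ are within distance $2$ of $\Bad_0$.
\end{proposition}
\begin{proof}
Consider a component of $\Delta$. If each of its vertices is connected to a vertex at distance at least $w$, then the component lies in T-Bad cells. Otherwise its diameter is less than $2w$. It then either has an odd vertex, in which case it lies in cells within distance $2$ of $\Bad_0$, or it is trivial. This proves the case $k=0$.

Assume the claim for some $k<k_*$, so that the defects are the odd vertices of $\Gamma_k$. Let $x\in\Bad_k\setminus\Bad_{k+1}$. Every point of $\Bad_k$ within $10a_k$ of $x$ is within $a_k$ of $x$. Hence every vertex of $\Gamma_k$ within $9a_k$ of $x$ is within $2a_k$ of $x$. The part $\Gamma^x$ of $\Gamma_k$ in this smaller ball is therefore a union of components, and contains an even number of defects.

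The balls of radius $2a_k$ around these defects all contain $x$, and lie within $4a_k$ of $x$. The balls around all other defects are farther than $7a_k$ from $x$. So the defects of $\Gamma^x$, if there are any, are exactly the defects of one component of $N$, and this component passes the test in Line 4. The sum of $\Gamma^x$ and the edges added for it has even degrees and lies within $4a_k$ of $x$. It is trivial, because $8a_k+1<M$.

Two points $x,x'$ of $\Bad_k\setminus\Bad_{k+1}$ are at distance at most $a_k$ or more than $10a_k$. The sets $\Gamma^x$ and $\Gamma^{x'}$ are equal in the first case and disjoint in the second. Once all these sets are removed, the rest of $\Gamma_k$ is within $a_k$ of $\Bad_{k+1}$. Every other edge added in this step is within $8a_k$ of a defect of this remainder. Since $9a_k\le a_{k+1}$, the claim follows for $k+1$.
\end{proof}

In particular, if $\Bad_{k_*}=\emptyset$, then $\xi(\Delta)=\xi(F)$, and {\ttfamily Clean-Up} returns $\xi(Z)$.

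\subsection{Global Analysis}

\begin{lemma}\label{lem:levels}
If $w$ is a sufficiently large constant, then $\PP[x\in\Bad_k]\le\exp(-2^k)$ for all $x$ and $k$.
\end{lemma}
\begin{proof}
Let $r_k=10\sum_{j<k}a_j$, so that $r_k<a_k/2$. We claim that $x\in\Bad_k$ forces $\Bad_0$ to contain one of at most $n_k$ fixed sets, each consisting of $2^k$ cells within distance $r_k$ of $x$, where
\[ n_0=1,\qquad n_{k+1}=(21a_k)^dn_k^2 . \]
Indeed, for $x\in\Bad_{k+1}$, take $y$ as in the definition of $\Bad_{k+1}$ and take the union of the sets for $x$ and $y$. These two sets are disjoint because $|x-y|>a_k>2r_k$.

The recursion gives $n_k\le C_0^{2^k}$, where $\log C_0=\sum_{j\ge0}2^{-j-1}d\log(21a_j)<\infty$. By Lemma \ref{lem:sparse}, $\PP[x\in\Bad_k]\le(C_0\delta)^{2^k}$. Choose $w$ with $C_0\delta\le1/e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algo}(ii)]
Since $2^{k_*}\ge M^{1/5}/4$, the failure probability is at most $M^d\exp(-M^{1/5}/4)$. For fixed $w$, {\ttfamily Local-Sample} draws from a distribution of constant size in each cell. Step $k$ of {\ttfamily Clean-Up} takes time $O(|N|+1)$ by breadth-first search. By Proposition \ref{prop:inv}, $N$ lies within $3a_k$ of $\Bad_k$. The expected total time is therefore at most
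\[ CL^d+CM^d\sum_{k\ge0}(6a_k+1)^d\exp(-2^k)=O(L^d).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algo}(iii)]
Let $F$ be a smallest edge set of $\ZZ_M^d$ with $\partial F=D_0$. It can be found in polynomial time by matching \cite{ej}. If decoding fails, then $\Gamma_0+F$ contains a cycle $\gamma$ with non-zero class, of some length $n\ge M$. By minimality of $F$, at least half of its edges lie in $\Gamma_0$. Hence at least $n/(2\cdot5^d)$ of the at most $5^dn$ cells within distance $2$ of $\gamma$ are T-Bad. By Lemma \ref{lem:sparse}, the failure probability is at most
\[ \sum_{n\ge M}M^d\,3^{dn}\,2^{5^dn}\,\delta^{n/(2\cdot5^d)} . \]
This is at most $Ce^{-cL}$ when $w$ is a sufficiently large constant.
\end{proof}

\section{Lower Bound for Cubes and Tori}
\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\ell=2\lfloor L/8\rfloor$. Since $p\ge p_c$, Theorem \ref{thm:main} and \eqref{eq:fb} give $\beta(R_1(\ell,3))\ge2\varepsilon_d$. Let $H$ be the graph of this patch with the edges inside its two end faces removed. By Lemma \ref{lem:union}, there are vertices $u,v$ on the two faces with
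\[ \beta(H,\{u\},\{v\})\ge2\varepsilon_d(3\ell+1)^{-2(d-1)} . \]
Stack four copies of $H$ along the first axis, each the reflection of the previous one in their common face. The image of the terminal vertex after four copies is $u+4\ell e_1$. Append $L-4\ell<8$ single edges in the direction $e_1$, each of which has $\beta=2\sqrt{p(1-p)}$. We obtain a chain of edge-disjoint patches $(H_j,\{u_{j-1}\},\{u_j\})$, $1\le j\le k$, with $k\le11$, $u_0=u$ and $u_k=u+Le_1$. Since $3\ell<L$, the chain fits in the cube $[0,L]^d$. It also fits in the torus, where $u_k=u_0$.

Let $(s^j,\xi^j)$ be the syndrome and logical bit of the $j$-th patch. Let $O$ consist of the errors outside the chain, all the $s^j$, and all the sums $\xi^1+\xi^j$. The errors of $H_j$ have boundary $\xi^j$ at $u_{j-1}$, and boundary $\xi^j+\sum_vs^j_v$ at $u_j$. So $O$ determines the observed syndrome, both in the cube and in the torus.

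The logical bit of the cube equals $\xi^1$ up to a function of $O$. The same is true of the first coordinate of the class on the torus. Indeed, given $s$, we may compute that coordinate on the cut between the hyperplanes with first coordinate $0$ and $1$, and $H_1$ is the only patch of the chain that crosses this cut.

By \eqref{eq:prod}, the Bhattacharyya parameter of either bit, given the observed syndrome, is at least
\[ \prod_{j=1}^k\beta(\xi^j|s^j)\ge cL^{-8(d-1)} . \]
The theorem follows from \eqref{eq:fb}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:life}]
The first claim is Theorem \ref{thm:main}(c). For the second, pass to a sub-patch made of $n=\lfloor T/(L+1)\rfloor$ vertex-disjoint cubes. Its logical bit is the sum of $n$ independent bits, each with its own syndrome, and the quantity $1-2f$ is multiplicative over such sums. By Lemma \ref{lem:mono} and Theorem \ref{thm:lower},
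\[ 1-2f\le(1-2cL^{-32})^n , \]
which tends to $0$.
\end{proof}

\section{Related Work}
\label{sec:related}

The term ``information graph'' and the use of sparse bad cells are taken from \cite{abs}, which does not consider codes. The percolation bound of that paper was sharpened in \cite{ab,pw}, again by comparison with independent percolation. Comparing two samples through their disagreements goes back to van den Berg \cite{vdb}. Exchanging a path between two edge configurations is the switching argument of \cite{ghs,aiz}, and it also underlies \cite{js}. Lemmas \ref{lem:info}--\ref{lem:two} are direct uses of these ideas. Finite-size criteria for exponential decay are due to Hammersley \cite{ham} and Kesten \cite{kesten} in percolation, where oblong boxes also appear, and to Simon \cite{simon} and Lieb \cite{lieb} for ferromagnets. The new ingredient here is Lemma \ref{lem:union}, which makes such a criterion available in a frustrated, disordered model. Applied to single paths, it gives a path-counting bound of the type used in \cite{dklp}.

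The Markov length was introduced in \cite{sh} and extended to noisy measurements in \cite{neh}. The closest rigorous work is that of Yang, Kim, Vijay and Lee \cite{ykvl}. They treat general quantum LDPC states, and for the toric code they cover $p<0.029$ and $p>0.146$. Like them, we pass from a coupling to an entropy bound. Our result is restricted to matching graphs, but it holds throughout the decodable phase.

With perfect measurements and bit-flip noise, planarity permits exact optimal decoding in polynomial time \cite{bsv,bazzi}. For general matching graphs, Tobias, Breuckmann and Placke \cite{worm} bound the mixing time of a worm sampler in terms of a defect susceptibility. Decoding in overlapping windows appears in \cite{skoric,bombin}, and quasi-local decoders are studied in \cite{sh,dgg}. The routine {\ttfamily Clean-Up} and its analysis follow G\'acs \cite{gacs} and Bravyi and Haah \cite{bh}. What is new in Theorem \ref{thm:algo} is that a finite-range first stage reduces every decodable noise level to the weak noise that those methods require.

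\section{Conclusions and Open Problems}

For translation-invariant matching graphs, decodability, exponential error suppression and exponential decay of the conditional mutual information of the syndrome are equivalent. Each of them implies decodability in linear expected time. Several questions remain.
\\

\emph{1) Exact cubes and tori} - Does $f(\TT_L)$ stay bounded away from zero for $p\ge p_c$? Theorem \ref{thm:lower} leaves open an interval above $p_c$ in which it tends to zero at a polynomial rate or more slowly. Excluding this seems to require a Russo--Seymour--Welsh theory for $\beta$.
\\

\emph{2) The Nishimori point} - For $d=2$, one expects $p_c$ to be the point at which the magnetization of the associated random-bond Ising model vanishes. We have not proved this.
\\

\emph{3) Beyond matching graphs} - When $X$ and $Z$ errors are correlated and decoded jointly, a single path can no longer be swapped on its own. Does Theorem \ref{thm:main} hold for the joint decoding of depolarizing noise, or for color codes?

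\begin{thebibliography}{99}
\bibitem{abs} E. Abbe, F. Baccelli and A. Sankararaman. Community detection on Euclidean random graphs. arXiv:1706.09942.
\bibitem{ab} E. Abbe and E. Boix-Adser\`a. An information-percolation bound for spin synchronization on general graphs. \emph{Ann. Appl. Probab.} 30, 2020.
\bibitem{aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.
\bibitem{bazzi} L. Bazzi. Improved decoding algorithms for surface codes under independent bit-flip and phase-flip errors. arXiv:2601.00972.
\bibitem{vdb} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152, 1993.
\bibitem{bombin} H. Bomb\'in et al. Modular decoding: parallelizable real-time decoding for quantum computers. arXiv:2303.04846.
\bibitem{bh} S. Bravyi and J. Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} 111, 2013.
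\bibitem{bsv} S. Bravyi, M. Suchara and A. Vargo. Efficient algorithms for maximum likelihood decoding in the surface code. \emph{Phys. Rev. A} 90, 2014.
\bibitem{dgg} H. Dehghani, S. Gopalakrishnan and M. Gullans. Error-adaptive quasi-local decoding of the toric code. arXiv:2608.27740.
\bibitem{dklp} E. Dennis, A. Kitaev, A. Landahl and J. Preskill. Topological quantum memory. \emph{J. Math. Phys.} 43, 2002.
\bibitem{ej} J. Edmonds and E. L. Johnson. Matching, Euler tours and the Chinese postman. \emph{Math. Programming} 5, 1973.
\bibitem{gacs} P. G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32, 1986.
\bibitem{ghs} R. B. Griffiths, C. A. Hurst and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11, 1970.
\bibitem{ham} J. M. Hammersley. Percolation processes: lower bounds for the critical probability. \emph{Ann. Math. Statist.} 28, 1957.
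\bibitem{hpp} A. Honecker, M. Picco and P. Pujol. Universality class of the Nishimori point in the 2D $\pm J$ random-bond Ising model. \emph{Phys. Rev. Lett.} 87, 2001.
\bibitem{js} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{kesten} H. Kesten. \emph{Percolation Theory for Mathematicians}. Birkh\"auser, 1982.
\bibitem{lieb} E. H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{neh} A.-R. Negari, T. D. Ellison and T. H. Hsieh. Spacetime Markov length: a diagnostic for fault tolerance via mixed-state phases. arXiv:2412.00193.
\bibitem{ohno} T. Ohno, G. Arakawa, I. Ichinose and T. Matsui. Phase structure of the random-plaquette $Z_2$ gauge model: accuracy threshold for a toric quantum memory. \emph{Nucl. Phys. B} 697, 2004.
\bibitem{pw} Y. Polyanskiy and Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. \emph{Math. Stat. Learn.} 2, 2020.
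\bibitem{sh} S. Sang and T. H. Hsieh. Stability of mixed-state quantum phases via finite Markov length. arXiv:2404.07251.
\bibitem{simon} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{skoric} L. Skoric, D. E. Browne, K. M. Barnes, N. I. Gillespie and E. T. Campbell. Parallel window decoding enables scalable fault tolerant quantum computation. \emph{Nature Commun.} 14, 2023.
\bibitem{worm} Z. Tobias, N. P. Breuckmann and B. Placke. Optimal decoding with the worm. arXiv:2603.05428.
\bibitem{whp} C. Wang, J. Harrington and J. Preskill. Confinement-Higgs transition in a disordered gauge theory and the accuracy threshold for quantum memory. \emph{Ann. Phys.} 303, 2003.
\bibitem{ykvl} T.-H. Yang, A. D. Kim, A. Vijay and J. Y. Lee. Stability of quantum LDPC states under local Pauli noise. arXiv:2610.22357.
\end{thebibliography}

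\end{document}
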